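# The bifurcation set of a complex polynomial is neither Galois invariant nor computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the atypical values of an arbitrary complex polynomial in $n\ge4$ variables by a homotopy condition. We then show that for $n\ge 9$ no algebraic or algorithmic characterization exists. A polynomial with rational coefficients can be a $C^\infty$ fibration at one regular value and fail to be a fibration at a Galois conjugate value, and no algorithm computes its bifurcation set. As a by-product we answer a question of Zariski: the fundamental group of a plane curve complement need not be residually finite.

## 1. Introduction

A value $c$ of a polynomial $f:\mathbb C^n\to\mathbb C$ is *typical* if $f$ is a $C^\infty$ trivial fibration over a neighbourhood of $c$. The remaining values form the finite *bifurcation set* $B(f)$; see [Ve]. It contains the critical values and may contain others, caused by the behaviour of the fibres at infinity. The basic problem of the subject is to determine which regular values lie in $B(f)$.

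**Previous results.**

- For $n=2$, a regular value is typical exactly when the Euler characteristic of the fibre is locally constant (Suzuki [Su], Hà–Lê [HL]).
- Numerical criteria are also known when the singularities at infinity are isolated (Parusiński [Pa], Siersma–Tibăr [ST]), and there are results for Newton nondegenerate polynomials [NZ, Ta].
- For arbitrary singularities at infinity there are sufficient conditions. Tibăr [Ti] proved that a family of smooth affine hypersurfaces with constant global polar invariants $\gamma^*$ is $C^\infty$ trivial. Jelonek and Kurdyka [JK] compute a finite set containing $B(f)$.
- Maps with one-dimensional fibres admit homotopical and numerical criteria [Ng, JT1]. For maps $\mathbb C^4\to\mathbb C^2$, having connected diffeomorphic fibres does not imply local triviality [JT2].

To my knowledge, no general criterion for $n\ge3$ was known, nor any obstruction to a numerical one.

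**New results.** The first theorem makes no assumption at infinity. It applies in particular to the families of smooth hypersurfaces in [Ti] of dimension at least three.

**Theorem A.** *Let $f$ be a regular function on a smooth affine variety $X$ of dimension $n\ge4$, and let $c$ be a regular value. The following are equivalent.*

1. *$f$ is $C^\infty$ trivial at $c$.*
2. *$f$ is topologically trivial at $c$.*
3. *For all small $\varepsilon>0$, the inclusion $f^{-1}(c)\hookrightarrow f^{-1}\big([c,c+\varepsilon)\big)$ is a homotopy equivalence.*

The two main theorems say that condition 3 cannot be replaced by an algebraic or a computable one.

**Theorem B.** *There are $f\in\mathbb Q[x_1,\dots,x_9]$ and Galois conjugate algebraic regular values $\theta,\theta'$ such that $f$ is $C^\infty$ trivial at $\theta$ but not topologically trivial at $\theta'$.*

**Theorem C.** *There are an algebraic number $\theta$ and a computable sequence $f_m\in\mathbb Q[x_1,\dots,x_9]$, each having $\theta$ as a regular value, such that $\{m:\theta\in B(f_m)\}$ is not recursive.*

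Both extend to every $n\ge9$ by adding unused variables. Theorem B excludes every necessary and sufficient criterion that is preserved by automorphisms of $\mathbb C$. This includes all criteria in terms of polar multiplicities, Milnor numbers, Betti numbers, integral closure or étale homotopy types. In particular, no algebraic refinement of $\gamma^*$ turns Tibăr's sufficient condition into a characterization.

Theorem A leaves $n=3$ open, and Theorems B and C leave $3\le n\le8$ open.

**Corollary D.** *There is an algebraic curve in $\mathbb P^2$ whose complement has a fundamental group that is not residually finite.*

This question of Zariski is recorded as open in [YZ], where residual finiteness is proved in degrees at most five. Smooth projective varieties with non-residually finite groups were found by Toledo [To]; see also [HW]. That Galois conjugation can change the topology of a variety goes back to Serre [Se].

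**Method.** Theorem A adapts the h-cobordism argument of Lê–Ramanujam [LR] and uses an exhaustion argument in the spirit of Meigniez [Me]. Section 3 converts a question about meridians of a curve on a projective surface into a question about $B(f)$. Sections 4–6 construct suitable curves on ball quotients. The use of totally geodesic divisors is inspired by [To].

**Conventions.** Let $D$ be a hypersurface in a connected complex manifold $X$. The map $\pi_1(X\setminus D)\to\pi_1(X)$ is onto, and its kernel is normally generated by meridians. Meridians of the same irreducible component are conjugate.

An *arc* is a holomorphic germ $\alpha:(\mathbb C,0)\to X$ whose image is not contained in $D$. Its *centre* is $\alpha(0)$. A small positively oriented circle defines a conjugacy class $[\alpha]$ in $\pi_1(X\setminus D)$. If $\alpha$ meets $D$ with multiplicity $e$, this class depends only on the $e$-jet of $\alpha$. In algebraic statements we identify an arc with this jet. Normal closure is written $\langle\!\langle\ \rangle\!\rangle$.

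## 2. Proof of Theorem A

The implications $1\Rightarrow2\Rightarrow3$ are clear. Assume condition 3.

Embed $X$ as a closed subvariety of an affine space, and put $\rho=|x|^2$ and $X_\tau=f^{-1}(\tau)$. Choose $R_0<R_1$ such that $\rho|X_c$ has no critical value in $[R_0,\infty)$. Choose an open disc $D$ about $c$ such that:

- $f$ is a submersion over $D$ and is $C^\infty$ locally trivial over $D\setminus\{c\}$;
- $(f,\rho)$ is a submersion over $D\times[R_0,R_1]$.

The compact manifolds $M_\tau=X_\tau\cap\{\rho\le R_0\}$ form a trivial bundle over $D$, and $M_c\hookrightarrow X_c$ is a homotopy equivalence.

Let $I=[c,c+\varepsilon)$. For $\tau\in I\setminus\{c\}$, the inclusion $X_\tau\hookrightarrow f^{-1}(I)$ is a homotopy equivalence, because a manifold with boundary is equivalent to its interior. Condition 3 therefore makes $M_\tau\hookrightarrow X_\tau$ a homotopy equivalence. By isotopy extension, these pairs are locally trivial over $D\setminus\{c\}$. So the same conclusion holds for all $\tau\in D$.

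**Step 1: the end of each fibre is a collar.** Fix $\tau$ and work one component at a time. Take $R'>R_1$ beyond all critical values of $\rho|X_\tau$. Let $Y=X_\tau\cap\{R_0\le\rho\le R'\}$, with inner boundary $N$ and outer boundary $N'$.

A Morse perturbation of $\rho$ is strictly plurisubharmonic, so its indices are at most $n-1$. Its negative has indices at least $n-1\ge3$. Hence the inclusions
$$N\to M_\tau,\qquad N'\to Y,\qquad N'\to M_\tau\cup Y$$
are isomorphisms on $\pi_0$ and $\pi_1$. Since $M_\tau\to M_\tau\cup Y$ is a homotopy equivalence, $N\to Y$ is also an isomorphism on $\pi_1$. Excision in universal covers shows that it is a homotopy equivalence. By Poincaré–Lefschetz duality, $Y$ is an h-cobordism.

As $\dim_{\mathbb R}Y\ge6$, the weak h-cobordism theorem [St] gives $Y\setminus N'\cong N\times[0,1)$, whatever the Whitehead torsion. Thus
$$X_\tau\cap\{\rho\ge R_0\}\cong N\times[R_0,\infty).$$
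By uniqueness of collars, we may take the second coordinate $r$ equal to $\rho$ on $\{R_0\le\rho\le R_1\}$.

**Step 2: compression.** *Let $R_0\le a<b<R_1$, and let $K\subset f^{-1}(D)$ be compact. There is a fibre-preserving diffeomorphism of $f^{-1}(D)$ that is the identity on $\{\rho\le a\}$ and maps $K$ into $\{\rho<b\}$.*

We compose three flows of vector fields tangent to the fibres. Each field has compact support in $\{\rho>a\}$ and does not increase $\rho$ on $\{\rho\le R_1\}$. Each flow therefore maps $\{\rho<b\}$ into itself.

On $X_c$, the flow of a suitable field $-\chi\partial_r$ with $\chi\ge0$ compresses $K\cap X_c$ into $\{\rho<b\}$. Extend it to a field of the stated kind. Its flow compresses the part of $K$ over a neighbourhood $D_0$ of $c$.

Cover $D\setminus\{c\}$ by two contractible open sets $D_1,D_2$, and write $f(K)\setminus D_0=K_1\cup K_2$ with $K_j\subset D_j$ compact. Over $D_j$ the family is trivial, compatibly with $\rho$ on $\{R_0\le\rho\le R_1\}$. So the collars of Step 1 exist simultaneously over $D_j$, and a field $-\chi\partial_r$ compresses any given compact set over $K_j$. Apply this to the current image of $K$, first over $K_1$ and then over $K_2$.

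**Step 3: exhaustion.** Let $b_j\uparrow R_1$, and let $E_j$ be a compact exhaustion of $f^{-1}(D)$. Step 2 gives fibre-preserving diffeomorphisms $G_j$ such that $G_j(E_j)\subset\{\rho<b_j\}$ and $G_{j+1}G_j^{-1}$ is the identity on $\{\rho\le b_j\}$. The sequence is eventually constant on every compact set. Its limit is a fibre-preserving diffeomorphism onto $f^{-1}(D)\cap\{\rho<R_1\}$, which is a trivial bundle by Ehresmann's theorem. ∎

## 3. From curves on surfaces to polynomials

A *test* $\mathfrak t=(S,A,C,\alpha_1,\dots,\alpha_\nu)$ consists of the following data over $\overline{\mathbb Q}$: a smooth connected projective surface $S$, a reduced curve $A\subset S$, an irreducible component $C$ of $A$, and arcs $\alpha_j$ relative to $A$. We require $\alpha_1,\alpha_2$ to be centred at distinct nodes $p_1,p_2$ of $A$ at which $C$ meets another component, and to be transverse to both branches there.

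- The test is *collapsing* if some open set $\Omega\subset S(\mathbb C)$, homeomorphic to a ball, contains all the centres, and the $[\alpha_j]$ normally generate $\pi_1(\Omega\setminus A)$.
- It is *essential* if a meridian of $C$ has infinite order in $G=\pi_1(S\setminus A)/\langle\!\langle[\alpha_1],\dots,[\alpha_\nu]\rangle\!\rangle$.

**Proposition 1.** *For every test $\mathfrak t$ there are an algebraic number $\theta\ne0$ and a polynomial $f\in\mathbb Q[x_1,\dots,x_9]$ with no nonzero critical value such that, for all $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$:*

- *if $\mathfrak t^\sigma$ is collapsing, then $\sigma\theta\notin B(f)$;*
- *if $\mathfrak t^\sigma$ is essential, then $f$ is not topologically trivial at $\sigma\theta$.*

*Suppose tests $\mathfrak t_m$, $m\ge1$, differ only in the last arc, which is $t\mapsto(t^m,t)$ in fixed algebraic local coordinates. Then $\theta$ can be fixed and $f$ can be computed from $m$.*

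The rest of this section proves the proposition.

### 3.1. Passing to an affine space

Choose a line bundle $\mathcal L$ on $S$ so ample that the 2-jets of its sections at any three distinct points can be prescribed independently. Put
$$V=H^0(S,\mathcal L)^{\oplus2},\qquad W=\{(y,s)\in S\times V:s(y)=0\}.$$
Let $q:W\to S$ and $\varpi:W\to V$ be the projections. The map $q$ is a vector bundle.

Call a zero of $s$ *simple* if it has length one and *double* if it has length two. Let $U\subset V$ consist of the sections whose zeros are all simple and lie off $A$. Then $U'=\varpi^{-1}(U)$ is a finite covering of $U$.

Let $W^\circ\subset W$ be the open set where all zeros of $s$ are simple and those other than $y$ lie off $A$. Thus $U'=W^\circ\setminus q^{-1}(A)$.

Vanishing at a given point imposes two conditions, and non-simplicity imposes one more. Moving the point recovers two parameters, or one if it stays on $A$. Independence of jets now gives the following facts.

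**(G1)** A general section vanishing at one or two prescribed points has only simple zeros and no other zero on $A$.

**(G2)** $V\setminus U$ is a hypersurface. It is the union of the irreducible discriminant $\Delta$ and the irreducible sets $\varpi(q^{-1}C')$, for the components $C'$ of $A$. A general member of $\Delta$ has one double zero, otherwise simple zeros, and no zero on $A$.

**(G3)** Let $y_0$ be a smooth point of $A$. Outside codimension two in $W_{y_0}$, a section not in $W^\circ$ violates the definition at exactly one zero, in one of three ways:

- (a) there is a second simple zero at a smooth point of $A$;
- (b) there is a double zero off $A$;
- (c) $y_0$ is a double zero whose direction is transverse to $A$.

Independence of jets also gives local coordinates on $V$. The positions of two simple zeros are independent functions. Near a double zero, take coordinates $(\xi,\eta)$ on $S$ with $d\xi$ nonzero on its direction. The zero schemes of nearby sections are
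$$\xi^2-c_1\xi+c_2=0,\qquad \eta=c_3\xi+c_4. \tag{1}$$
The functions $c_i$ and the position of any one simple zero are independent. If there is no other multiple zero, $\Delta$ has the local equation $c_1^2=4c_2$.

By (G1), we can lift each $\alpha_j$ to an arc $\tilde\alpha_j$ in $W^\circ$, using a local algebraic section of $q$. Put $\beta_j=\varpi\tilde\alpha_j$. Let $\beta_{\nu+1}$ be an arc meeting $\Delta$ with multiplicity two at a general point. Define
$$\bar\pi=\pi_1(U)/\langle\!\langle[\beta_1],\dots,[\beta_{\nu+1}]\rangle\!\rangle .$$

Finally, choose $s_*$ vanishing at $p_1,p_2$ as in (G1). At $s_*$, the hypersurface $V\setminus U$ has four normal crossing branches. Let $a_1,a_2$ be the meridians of the branches coming from $p_1$, and $a_3,a_4$ those coming from $p_2$. Number them so that $a_1,a_3$ come from $C$. By (G2), **$a_1$ and $a_3$ are conjugate in $\pi_1(U)$**.

We make all these choices over $\overline{\mathbb Q}$. The conditions on them are algebraic, so their conjugates are admissible choices for the conjugate tests.

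**Lemma 2.** *If $\mathfrak t$ is essential, then $\bar\pi$ acts on a set so that $a_1a_2a_3a_4$ acts trivially, and $\prod a_i^{n_i}$ acts trivially only if $n_1=n_2$.*

*Proof.* Let $\tilde Y\to S\setminus A$ be the covering with group $G$. Pull it back to $U'$ by $q$, and compose with the finite covering $U'\to U$. This gives a covering of $U$ whose fibre over $s$ is $\bigsqcup_{s(x)=0}\tilde Y_x$.

Along $\beta_j$ with $j\le\nu$, one zero follows $\alpha_j$ and the others make small loops away from $A$. Along $\beta_{\nu+1}$, all zeros return to their positions within small balls disjoint from $A$. Along $a_1a_2a_3a_4$, two zeros describe $[\alpha_1]$ and $[\alpha_2]$. All these monodromies are trivial.

On the sheets over the zero near $p_1$, the element $\prod a_i^{n_i}$ acts as the $(n_1-n_2)$-th power of a meridian of $C$. ∎

**Lemma 3.** *If $\mathfrak t$ is collapsing, then $a_1=1$ in $\bar\pi$.*

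*Proof.* Put $\Pi=\pi_1(U'\cap q^{-1}\Omega)$ and
$$\mathcal M=\ker\big(\Pi\to\pi_1(W^\circ\cap q^{-1}\Omega)\big),\qquad
\mathcal N=\ker\big(\Pi\to\pi_1(\Omega\setminus A)\big).$$
The group $\mathcal M$ is normally generated by one meridian of $q^{-1}(L)$ for each irreducible component $L$ of $A\cap\Omega$. It contains the classes $[\tilde\alpha_j]$.

The map $U'\to S\setminus A$ is a surjective submersion with connected fibres. It is a topological fibration over a dense Zariski open set $S_0$ [Ve]. Consequently $\Pi\to\pi_1(\Omega\setminus A)$ is onto, and $\mathcal N$ is the image of the fundamental group of any fibre over $S_0\cap\Omega$. To see this, use the homotopy sequence over $S_0\cap\Omega$, and note that meridians of the extra curves removed from $\Omega\setminus A$ lift to loops trivial in $\Pi$. This is the argument of [No, Lemma 1.5].

Write bars for images in $\bar\pi$. We claim that
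$$[\bar{\mathcal M},\bar{\mathcal N}]=1. \tag{2}$$
Since $\mathcal N$ is normal, it suffices to treat one meridian for each $L$. Fix a smooth point $y_0$ of $A$ on $L$.

First, at each point described in (G3), the local fundamental group of $U'$ has abelian image in $\bar\pi$. In cases (a) and (b), the complement of $U'$ has normal crossings. In case (c), use (1) with $A=\{\xi=0\}$. The two roots $\xi,\xi'$ are part of a coordinate system on $W$, and $W\setminus U'$ is $\{\xi\xi'(\xi-\xi')=0\}$. The local group is generated by three meridians whose product is central. The meridian of $\xi=\xi'$ maps to the square of a meridian of $\Delta$, which dies in $\bar\pi$. So the image is abelian.

Now take a small disc $\mathbb D$ transverse to $L$ at $y_0$, with $\mathbb D\setminus\{y_0\}\subset S_0$. Trivialize $W$ linearly over $\mathbb D$, and fix a sequence $y_k\to y_0$ in the punctured disc. Choose an affine line $\lambda\subset W_{y_0}$ that is general for $y_0$ and for every $y_k$. By Zariski's theorem [HaL], $\pi_1(\lambda\cap W^\circ_{y_k})$ surjects onto $\pi_1(W^\circ_{y_k})$, and hence onto $\mathcal N$.

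The finitely many points of $\lambda\setminus W^\circ_{y_0}$ are of the types in (G3). Surround them by small disjoint discs $d_i$, and put $\lambda^\circ=\lambda\setminus\bigcup\operatorname{int}d_i$. The set $W\setminus W^\circ$ is closed and fibrewise conical, and it does not contain the direction of $\lambda$. After shrinking $\mathbb D$, we therefore have $\mathbb D\times\lambda^\circ\subset W^\circ$.

For large $k$, the group $\pi_1(\lambda\cap W^\circ_{y_k})$ is generated by loops in the discs $d_i$, joined to a base point by paths in $\lambda^\circ$. The meridian given by a circle in $\mathbb D$ can be slid along these paths. It then lies in the same local group as the loop in $d_i$, so the two commute in $\bar\pi$. This proves (2).

Because the test is collapsing, $\Pi=\langle\!\langle[\tilde\alpha_j]\rangle\!\rangle\,\mathcal N$. Thus $\bar\Pi=\bar{\mathcal N}$, and by (2), $\bar{\mathcal M}$ is a quotient of $\mathcal M/[\Pi,\mathcal M]$. This abelian group has one generator for each $L$. These generators map to a basis of $H_1(\Omega\setminus A)$, so
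$$\mathcal M/[\Pi,\mathcal M]\cong H_1(\Omega\setminus A).$$
The classes $[\tilde\alpha_j]$ generate this group and die in $\bar\pi$. Hence $\bar{\mathcal M}=1$. Finally, a meridian in $\mathcal M$ lying over $C$ maps to a conjugate of $a_1$. ∎

### 3.2. Making the relations central and descending to $\mathbb Q$

**Lemma 4.** *There are an algebraic number $\theta\neq0$ and polynomials $h,\ell_1,\dots,\ell_4\in\mathbb Q[t,z_1,\dots,z_4]$ with the following properties. On each hyperplane $t=\sigma\theta$, the $\ell_i$ are affine coordinates and $h=\ell_1\ell_2\ell_3\ell_4$. Put $\mathcal U=\{h\ne0\}\subset\mathbb C^5$ and $\pi=\pi_1(\mathcal U)$. Let $\iota_\sigma:\mathbb Z^4\to\pi$ be induced by the inclusion of the torus $\mathcal U\cap\{t=\sigma\theta\}$. Then:*

- *if $\mathfrak t^\sigma$ is collapsing, $\iota_\sigma(1,0,-1,0)=1$;*
- *if $\mathfrak t^\sigma$ is essential, $\ker\iota_\sigma\subset\{n_1=n_2\}$.*

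*Proof.* Let $H$ be a reduced equation of $V\setminus U$. Choose a number field $k=\mathbb Q(\theta)$, with $\theta\ne0$, over which all previous data are defined. Include among these $H$, the four tangent hyperplanes at $s_*$, and a point $s_0\in U$. Let $\mu$ be the minimal polynomial of $\theta$.

The Weil restriction $\mathbf V=\prod_{\sigma:k\to\mathbb C}V^\sigma$ and the polynomial $\mathbf H=\prod H^\sigma$ are defined over $\mathbb Q$. Put $\mathbf U=\{\mathbf H\ne0\}=\prod U^\sigma$. Embed $V$ in $\mathbf V$, over $k$, by setting the other coordinates equal to $s_0^\sigma$.

The numbers $\sigma\theta+j$, for $0\le j\le\nu+1$, are distinct, as one sees by taking traces. Let $e_j=\operatorname{ord}(H\circ\beta_j)$ and choose $N>\max e_j$. The Chinese remainder theorem gives a polynomial map $\phi:\mathbb C\to\mathbf V$ over $\mathbb Q$ with
$$\phi(\theta)=s_*,\qquad \phi(\theta+j+t)\equiv\beta_j(t)\pmod{t^N}\quad(1\le j\le\nu+1).$$
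For $z\in\mathbf V$, define $\Phi$ and $h$ by
$$\Phi(t,z)=\phi(t)+\mu(t)\prod_{j=1}^{\nu+1}\mu(t-j)^N\,z,\qquad
\mathbf H\circ\Phi=\mu(t)^4\prod_{j=1}^{\nu+1}\mu(t-j)^{e_j}\cdot h(t,z).$$
Then $h$ is a polynomial over $\mathbb Q$. On $t=\sigma\theta+j$ with $j\ge1$, it is a nonzero constant. On $t=\theta$, it is a product of four independent affine forms over $k$, because it is the pullback of the tangent cone equation at $s_*$ by an affine isomorphism. Lift these forms to $\ell_i\in\mathbb Q[t,z]$.

Away from the hyperplanes $t=\sigma\theta+j$, the map $(t,\Phi)$ identifies $\{h\ne0\}$ with the product of a punctured line and $\mathbf U$. The group of the punctured line is free on loops $\tau_{\sigma,j}$. Restoring a hyperplane imposes the relation $\tau_{\sigma,j}\gamma_{\sigma,j}=1$. Here $\gamma_{\sigma,j}\in\pi_1(U^\sigma)$ is $[\beta_j^\sigma]$ for $j\ge1$, and is the element $a_1a_2a_3a_4$ of the conjugate test for $j=0$.

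Eliminating the $\tau_{\sigma,j}$ shows that $\pi_1\{h\ne0\}$ is obtained from $\prod\pi_1(U^\sigma)$ by making every $\gamma_{\sigma,j}$ central. The loops around the $\ell_i$ in $t=\sigma\theta$ represent $a_i\in\pi_1(U^\sigma)$, as one sees by moving them to a nearby value of $t$.

If $\mathfrak t^\sigma$ is collapsing, Lemma 3 puts $a_1$ in the normal closure of the $\gamma_{\sigma,j}$. So $a_1$ becomes central, and equals its conjugate $a_3$. If $\mathfrak t^\sigma$ is essential, project to $\pi_1(U^\sigma)$ and use the action of Lemma 2. All the elements made central act trivially, so the action descends. This gives the second assertion.

Finally, restrict to a general five-dimensional affine subspace over $\mathbb Q$. This preserves the fundamental group, by the Zariski–Lefschetz theorem [HaL], and makes the $\ell_i$ coordinates on each hyperplane $t=\sigma\theta$. ∎

### 3.3. The polynomial

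Put
$$p(s,u,v)=\frac{(1+su)^2-(1+sv)^3}{s}\in\mathbb Z[s,u,v].$$
This polynomial is familiar from the tom Dieck–Petrie surfaces. With $\mu$ as above, set
$$g_0=\mu(t),\qquad g_1=\ell_1-\ell_2\,p(h-t,u,v),\qquad
\boxed{f=h\,(1+y_0g_0+y_1g_1).}$$
The nine variables are $t,z_1,\dots,z_4,u,v,y_0,y_1$.

Let $T=\mathcal U\times\mathbb C^2_{u,v}$ and $Z=\{g_0=g_1=0\}\subset T$. For each root $\theta'$ of $\mu$, the functions $h,\ell_1/\ell_2,\ell_2,\ell_4$ are coordinates on the torus $\mathcal U\cap\{t=\theta'\}$. Hence $dg_0,dg_1,dh$ are independent along $Z$, and
$$Z\cap\{t=\theta'\}\cong\{(h,u,v):h\ne0,\ p(h-\theta',u,v)\ne0\}\times(\mathbb C^*)^2. \tag{3}$$
Over $T\setminus Z$, the function $f$ is a nonconstant affine function of $(y_0,y_1)$. On $\Sigma=Z\times\mathbb C^2$ it equals $h$. So $f$ has no nonzero critical value, and $\Sigma$ is transverse to its fibres.

Fix $c=\sigma\theta$ and a short interval $I=[c,c+\varepsilon)$. Subscripts $c$ and $I$ denote preimages under $f$, or under $h$ for subsets of $Z$. Write $X=\mathbb C^9$.

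The space $X_I\setminus\Sigma$ is an affine line bundle over $(T\setminus Z)\times I$. Therefore $X_c\setminus\Sigma\to X_I\setminus\Sigma$ is a homotopy equivalence. Since $Z$ and $\Sigma$ have real codimension four, $X_c$ and $X_I$ are connected, and projection to $\mathcal U$ identifies both fundamental groups with $\pi$. The Thom isomorphism and the five lemma show that
$$H_*(X_I,X_c;\mathbb Z\pi)=0\iff H_*(Z_I,Z_c;\mathbb Z\pi)=0. \tag{4}$$
By Whitehead's theorem and Theorem A, this vanishing is equivalent to $C^\infty$ triviality at $c$, and also to topological triviality at $c$.

The components of $Z_I$ with $\theta'\ne c$ are products with $I$, by the substitution $(u,v)\mapsto(1+su,1+sv)$ with $s=h-\theta'\neq0$. By (3), the remaining pair is $(J,J_0)\times(\mathbb C^*)^2$, where
$$J=\{(s,u,v):0\le s<\varepsilon,\ p\ne0\},\qquad J_0=\{s=0,\ 2u-3v\ne0\}.$$

Consider the infinite cyclic covers defined by $p$. The cover of $J_0$ is contractible. The space $J$ is homotopy equivalent to its interior, and hence to the complement of the cuspidal cubic. Its cover is therefore equivalent to the Milnor fibre of the cusp. So the relative homology of the covers is concentrated in degree one, where it is the Alexander module of the trefoil:
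$$\mathbb Z[\zeta],\qquad \zeta^2-\zeta+1=0.$$

Let $\Lambda_0=\{n\in\mathbb Z^4:\sum n_i=0\}$, the fundamental group of $\{t=c,\ h\in I\}\subset\mathcal U$. Since $p=\ell_1/\ell_2$ on $Z$, we obtain
$$H_{j+1}(Z_I,Z_c;\mathbb Z\pi)\cong\operatorname{Tor}_j^{\mathbb Z\Lambda_0}(\mathbb Z\pi,\mathbb Z[\zeta]). \tag{5}$$
Here $n\in\Lambda_0$ acts on $\mathbb Z\pi$ through $\iota_\sigma$, and on $\mathbb Z[\zeta]$ by $\zeta^{n_1-n_2}$. The relative $H_0$ is zero.

If $\mathfrak t^\sigma$ is collapsing, the element $\delta=(1,0,-1,0)$ acts trivially on $\mathbb Z\pi$. The groups (5) are then annihilated by both $\delta-1$ and $\delta^2-\delta+1$. They vanish, and $c$ is typical.

If $\mathfrak t^\sigma$ is essential, the action on $\mathbb Z[\zeta]$ factors through the subgroup $\Lambda_1=\iota_\sigma(\Lambda_0)$ of $\pi$. Then $\operatorname{Tor}_0=\mathbb Z\pi\otimes_{\mathbb Z\Lambda_1}\mathbb Z[\zeta]$. This is nonzero because $\mathbb Z\pi$ is free over $\mathbb Z\Lambda_1$. So $f$ is not topologically trivial at $c$.

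### 3.4. Effectivity

For the tests $\mathfrak t_m$, all data of §3.1 are fixed except $\beta_\nu(t)=\Psi(t^m,t)$. Here $\Psi$ is a fixed tuple of algebraic power series over a number field. So $k$ and $\theta$ can be fixed, and $\phi,h,\ell_i$ can be computed from $m$.

To find the five-dimensional subspace, search through the rational affine subspaces in parallel. For each one, semialgebraic triangulation [BPR] computes presentations of the two fundamental groups and the map between them. If the map is an isomorphism, enumeration finds an inverse and verifies it. The coordinate conditions are checked by linear algebra. A suitable subspace exists, so the search ends. This proves Proposition 1. ∎

## 4. Line arrangements in ball quotients

Let $\mathcal O$ be the ring of integers of $\mathbb Q(\sqrt2,i)$. Let $\mathbb B\subset\mathbb P^2$ be the ball on which the Hermitian form $|z_1|^2+|z_2|^2-\sqrt2|z_0|^2$ is negative. The special unitary group $\Gamma_0$ of this form over $\mathcal O$ is a cocompact lattice.

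A *line* is a nonempty intersection of $\mathbb B$ with a projective line. It is *rational* if it is $v^\perp$ for some $v\in\mathcal O^3$. Rational points and lines are dense, as are the rational lines through a rational point.

Fix rational lines $L_1,\dots,L_d$ whose boundary circles are pairwise disjoint. Choose a relatively compact open ball $\Omega\subset\mathbb B$ that meets every line, contains all intersection points, and satisfies
$$\pi_1\Big(\Omega\setminus\bigcup L_i\Big)\cong\pi_1\Big(\mathbb B\setminus\bigcup L_i\Big).$$
For a torsion-free subgroup $\Gamma\subset\Gamma_0$ of finite index, put
$$S=\Gamma\backslash\mathbb B,\qquad \mathcal A=\bigcup_i\Gamma L_i,\qquad A=\Gamma\backslash\mathcal A,\qquad \Gamma_i=\operatorname{Stab}_\Gamma(L_i).$$
Then $S$ is a smooth projective surface and $A$ is an algebraic curve. Both are defined over $\overline{\mathbb Q}$, by the theory of canonical models [De] and descent of finite étale covers.

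**Proposition 5.** *If $\Gamma$ lies in a sufficiently deep congruence subgroup, the following hold.*

1. *$\Omega$ embeds in $S$, we have $\mathcal A\cap\Omega=\bigcup L_i\cap\Omega$, and the $L_i$ are pairwise $\Gamma$-inequivalent.*
2. *The subgroup $\Lambda$ generated by the $\Gamma_i$ is their free product.*
3. *For every normal subgroup $\mathcal R$ of $\pi_1(\Omega\setminus A)$, the map*
$$\pi_1(\Omega\setminus A)/\mathcal R\longrightarrow\pi_1(S\setminus A)/\langle\!\langle\mathcal R\rangle\!\rangle$$
*is injective.*

*Proof.* We use a Klein–Maskit combination argument. Let $\mathrm{pr}_i:\mathbb B\to L_i$ be orthogonal projection. In unit ball coordinates with $L_i=\{z_2=0\}$, it is the first coordinate.

For a closed round disc $D_i\subset L_i$, put $H_i=\mathrm{pr}_i^{-1}(L_i\setminus D_i)$. As $D_i$ grows, $H_i$ shrinks to the circle $\partial L_i$. Choose the discs so large that, in the closed ball, the closures of the $H_i$ are pairwise disjoint, and the closure of $H_i$ misses $\overline\Omega$ and every $\overline{L_j}$ with $j\ne i$. Put $K=\overline\Omega\cup\bigcup D_i$.

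Write $L_i=v_i^\perp$. Only finitely many vectors $v\in\Gamma_0v_i$ satisfy $v^\perp\cap K\ne\emptyset$. Indeed, these vectors are integral and have fixed Hermitian norm. They are bounded at the given complex place by the intersection condition, and at the other place because the form is definite there. A congruence $v\equiv v_i$ of high level therefore forces $v=v_i$. So for deep $\Gamma$,
$$\gamma L_i\cap K\ne\emptyset\ \Rightarrow\ \gamma\in\Gamma_i,\qquad
\gamma K\cap K\ne\emptyset\ \Rightarrow\ \gamma=1. \tag{6}$$
This proves part 1. It also gives $\gamma(\mathbb B\setminus H_i)\subset H_i$ for $1\ne\gamma\in\Gamma_i$, so part 2 follows by ping-pong.

For part 3, consider the tiles
$$E=\mathbb B\setminus\bigcup H_i,\qquad F_i=\mathrm{pr}_i^{-1}\big(L_i\setminus\Gamma_i\operatorname{int}D_i\big).$$
The tile $E$ meets $F_i$ along the wall $\partial H_i$. The walls of $F_i$ are the $\Gamma_i$-translates of this wall. Each wall separates $\mathbb B$. Starting from $E$ and crossing walls, we obtain the $\Lambda$-translates of the tiles, with disjoint interiors and adjacent along a tree.

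Distinct walls of a tile are at hyperbolic distance bounded below. For $E$ this follows from the choice of the $H_i$. For $F_i$ it follows from (6), because $\mathrm{pr}_i$ does not increase distances. Hence the tiles form a locally finite cover of $\mathbb B$.

Put $\mathcal T=\bigcup_i\Lambda L_i$. The line $L_i$ meets only $F_i$ and the tiles adjacent to it. So $\mathcal T$ meets $E$ only in the original lines, and meets $F_i$ only in $L_i$.

Let $Q=\pi_1(\Omega\setminus A)/\mathcal R$. The quotient map defines a principal $Q$-covering of $\mathbb B\setminus\bigcup L_i$. Restrict it to $E\setminus\mathcal T$ and translate it to every $\lambda E\setminus\mathcal T$, for $\lambda\in\Lambda$.

We extend it over the other tiles. The space $F_i\setminus L_i$ is the product of a punctured disc with a plane from which a locally finite family of disjoint discs has been removed. Its fundamental group is $\mathbb Z\times F$, where $\mathbb Z$ is generated by the meridian and $F$ is free on loops around the removed discs. On all its walls, the given meridian monodromies are conjugate in $Q$. After conjugating each wall monodromy, we may take them equal to one element $a$. The other generator of each wall group then maps into the centralizer of $a$. These assignments define a homomorphism $\mathbb Z\times F\to Q$, which gives the required extension. The same argument applies to each translate of $F_i$.

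Gluing gives a $Q$-covering of $\mathbb B\setminus\mathcal T$, and so a homomorphism $\psi:\pi_1(\mathbb B\setminus\mathcal A)\to Q$. On $\gamma\Omega$ it is the translate of the original quotient map if $\gamma\in\Lambda$. Otherwise it is trivial, since $\gamma\Omega$ misses $\mathcal T$ by (6).

Thus $\psi$ kills every $\Gamma$-translate of $\mathcal R$. The normal closure of these translates in $\pi_1(\mathbb B\setminus\mathcal A)$ is the normal closure of $\mathcal R$ in $\pi_1(S\setminus A)$. Since $\psi$ restricts to the quotient map on $\Omega$, part 3 follows. ∎

## 5. Galois conjugation

**Proof of Theorem B.** By Proposition 1, it suffices to find a collapsing test with an essential conjugate.

Kazhdan [Ka] proved that some congruence subgroup of $\Gamma_0$ has positive first Betti number. Hence there is a nonconstant holomorphic function $\varphi$ on $\mathbb B$ whose differential is invariant under that subgroup.

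Take four affine lines in general position, and shrink the configuration towards the centre of the ball until $\pi_1(\mathbb B\setminus\bigcup L_i)=\mathbb Z^4$. Put $p_i=L_i\cap L_{i+1}$, with indices modulo four. After a small perturbation, the lines are rational and $\varphi(p_1)\ne\varphi(p_2)$. Choose $\Gamma$ as in Proposition 5 and inside Kazhdan's subgroup.

Let $m_i$ be the meridians of the $L_i$. Choose algebraic arcs $\alpha_i$ on $S$, centred at the $p_i$, with classes
$$m_1m_2,\qquad m_2m_3,\qquad m_3m_4,\qquad m_4m_1^2. \tag{7}$$
The first three are transverse to both lines, and the last is simply tangent to $L_1$. These classes generate $\mathbb Z^4$. We also regard the $\alpha_i$ as arcs in $\Omega\subset\mathbb B$.

Let $\mathrm{alb}:S\to\mathrm{Alb}$ be the Albanese map based at $p_1$. Let $k$ be a number field of definition for this map, the curves and the arcs. Lift the map to $\widetilde{\mathrm{alb}}:\mathbb B\to\operatorname{Lie}(\mathrm{Alb})$ with $p_1\mapsto0$. The vector $w=\widetilde{\mathrm{alb}}(p_2)$ is nonzero, because $\int_{p_1}^{p_2}d\varphi\ne0$.

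The group $\exp(\mathbb Qw)$ is nonzero and divisible, whereas $\mathrm{Alb}(k)$ is finitely generated by the Mordell–Weil theorem. So there are $N\ge1$ and $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/k)$ such that $\sigma$ moves the algebraic point $\exp(w/N)$.

Consider the connected finite étale Galois cover
$$S'=\{(x,z)\in S\times\mathrm{Alb}:Nz=\mathrm{alb}(x)\}=\Gamma'\backslash\mathbb B,$$
uniformized by $b\mapsto\big(b,\exp(\widetilde{\mathrm{alb}}(b)/N)\big)$. It is defined over $k$, as is the preimage $A'$ of $A$. Let $\mathfrak t$ consist of $S'$, $A'$, and the images of $L_2$ and the $\alpha_i$. This test is collapsing, using the image of $\Omega$.

The conjugate $\mathfrak t^\sigma$ has the same surface and the same curve $A'$. Its arcs are again lifts of the arcs $\alpha_i$ on $S$. So they are the images of $\gamma_i\alpha_i$ for some $\gamma_i\in\Gamma$. Since $\sigma$ fixes $(p_1,0)$ and moves $(p_2,\exp(w/N))$,
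$$\Gamma'\gamma_1\ne\Gamma'\gamma_2. \tag{8}$$

Form a graph whose vertices are the lines of $\mathcal A$. For each $\gamma\in\Gamma'\gamma_i$, join $\gamma L_i$ to $\gamma L_{i+1}$ by an edge labelled $\gamma$. The edges correspond to all lifts to $\mathbb B$ of the arcs of $\mathfrak t^\sigma$.

This graph is a forest. Indeed, the bipartite graph joining each $\gamma\in\Gamma$ to the four lines $\gamma L_i$ is a forest by Proposition 5(2). So all edges of a simple cycle in our graph would have the same label. They would then be the four sides of a single translated quadrilateral, which contradicts (8).

The group $H_1(\mathbb B\setminus\mathcal A)$ is free abelian on the meridians. Each edge imposes one of the two-term relations (7). Since the graph is a forest, we can assign nonzero rational numbers to all meridians so that these relations hold additively.

The resulting homomorphism $\pi_1(\mathbb B\setminus\mathcal A)\to\mathbb Q$ kills all lifted arcs. Hence it kills the normal closure of the arcs of $\mathfrak t^\sigma$ in $\pi_1(S'\setminus A')$. It kills no nontrivial power of a meridian. So $\mathfrak t^\sigma$ is essential. ∎

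**Proof of Corollary D.** Apply Lemma 4 to this test. The morphism $\mathbb C^*\to\mathcal U$ given by
$$t=\theta,\qquad(\ell_1,\ell_2,\ell_3,\ell_4)=(\lambda,1,\lambda^{-1},1)$$
is null-homotopic. It therefore pulls back every finite étale cover of $\mathcal U$ to a trivial cover. As $\mathcal U$ is defined over $\mathbb Q$, the conjugate morphism has the same property.

By the Riemann existence theorem, $\iota_\sigma(1,0,-1,0)$ dies in every finite quotient of $\pi_1(\mathcal U)$. By Lemma 4 it is nontrivial. A general plane section of $\mathcal U$ has the same fundamental group [HaL]. It is the complement in $\mathbb P^2$ of a curve containing the line at infinity. ∎

## 6. Undecidability

We first realize arbitrary finite presentations by lines in the ball.

**Lemma 6.** *Let $P$ be a finitely presented group and $x,b\in P$. There are rational lines with disjoint boundary circles, meeting only in nodes and triple points, and a distinguished node, with the following property.*

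*At each other intersection point take an arc transverse to the lines. At the distinguished node take the arc $(t^m,t)$, in coordinates given by equations of the two branches. For every $m\ge1$, the quotient of $\pi_1(\mathbb B\setminus\bigcup L_i)$ by these arcs is $P/\langle\!\langle x^mb\rangle\!\rangle$.*

*Moreover, some line with meridian $x^{\pm1}$ contains two undistinguished nodes.*

*Proof.* **Coordinates.** Identify $\mathbb B$ projectively with $\{\operatorname{Re}w>|z|^2\}$. Use the coordinates $z$, $v=\operatorname{Im}w$ and $\eta=\operatorname{Re}w-|z|^2>0$. For $(c,\tau)\in\mathbb C\times\mathbb R$ and $r>0$, consider the line
$$L(c,\tau):\quad w=2\bar cz-|c|^2+r^2+i\tau.$$
It is the graph of $\eta=r^2-|z-c|^2$ over its *shadow*
$$\{(z,v):|z-c|<r,\ v=\tau+2\operatorname{Im}(\bar cz)\}\subset\mathbb R^3.$$
The shadow is a flat disc centred at $(c,\tau)$, tangent there to the contact structure $dv=2\operatorname{Im}(\bar z\,dz)$. Heisenberg translations, rotations and dilations preserve this description.

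**The graph.** Choose a presentation of $P$ whose generators include $x,b$ and whose relators have length three. For each generator, take a trivalent tree with sufficiently many leaves. For each relator, identify three unused leaves of the appropriate trees to form a *relator vertex*. Join an unused leaf of the $x$-tree to one of the $b$-tree, forming a *special edge*.

Embed this graph in $\mathbb R^3$ with smooth Legendrian edges. We require each trivalent vertex to look, after a Heisenberg translation, like the three rays $\{v=0,\ z\in\omega^j\mathbb R_{\ge0}\}$, where $\omega=e^{2\pi i/3}$. The edges may be assigned to these rays in any prescribed order. Such an embedding exists by Legendrian approximation of arcs relative to their ends [Ge, §3.3].

Take $r$ small. Place points along each edge, with spacings between $1.5r$ and $1.6r$ in the arclength of its projection to the $z$-plane. At a relator vertex, start each edge at distance $0.75r$ from the vertex. At other vertices, start at the vertex itself. We may choose the parity of the number of points on each edge freely. Take the lines $L(c,\tau)$ for all these points.

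For small $r$, closed shadows are disjoint except for consecutive points and for the three points next to a relator vertex. For other pairs that are close in the graph, the planar discs $|z-c|\le r$ are disjoint. For pairs far apart in the graph, use the embedding and the fact that shadows have diameter $O(r)$.

**A presentation.** Call the region below a line, in the $\eta$ direction, its *cut*. The complement of all lines and cuts is contractible, by increasing $\eta$. As for a Wirtinger presentation, transversality gives one generator for each *face*, meaning a component of the set of points lying on exactly one cut. It gives one relation for each component of the set of points lying on exactly two cuts.

After normalization to $r=1$, a consecutive pair is arbitrarily close to $L(0,0),L(e,0)$ with $1.5\le e\le1.6$. These lines meet in a node above $z=e/2$. Their shadows meet transversally along the real segment $(e-1,1)$. In each shadow this is a slit from the boundary to an interior point. Slits arising from different consecutive pairs are disjoint, and they disconnect nothing. So each line not adjacent to a relator vertex has one generator, and a consecutive pair gives a commutation relation.

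At a relator vertex, the three lines $L_j=L(0.75r\omega^j,0)$ pass through one point above $z=0$. In the shadow of $L_j$, the other two shadows make slits through the origin. They reach the boundary only in the directions $\arg(\bar\omega^jz)=\pm150^\circ$. The part of the cut over $|\arg(\bar\omega^jz)|<150^\circ$, away from the slits, therefore lies in one face. Call its generator $m_j$.

The next line on the edge slits this face without meeting the other slits or disconnecting it. So the faces and relations internal to the triple are the same as for these three lines alone. They present the group of three concurrent lines.

For small $z_0>0$, the fibre $z=z_0$ meets the three cuts in parallel rays. These lie in the faces just chosen, since the relevant arguments are $0$ and $\pm120^\circ$. Hence the group of the triple is generated by $m_0,m_1,m_2$, subject only to their product, in a fixed order, being central. That product is the class of a transverse arc at the triple point.

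**The relations.** Distinguish one node on the special edge. At every other node, killing a transverse arc makes the two generators inverse to each other. Each tree thus carries a single generator, up to inversion. Choose the parities, and the order of the edges at relator vertices, so that the triple points impose the relators of $P$ and the two meridians at the distinguished node are $x$ and $b$. That node then imposes $x^mb=1$, together with the redundant relation $[x,b]=1$.

Finally, each line contains at most one triple point, and no two lines meet on the boundary sphere. We can therefore perturb to rational lines while preserving the triple points and the topological type. Any line in the middle of an ordinary edge of the $x$-tree gives the last assertion. ∎

**Proof of Theorem C.** Let $\mathcal S$ be a recursively enumerable, nonrecursive set of positive integers. Consider the HNN extension
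$$\langle x,y,z\mid[x^myx^{-m},z]=1\ \ (m\in\mathcal S)\rangle.$$
By Britton's lemma, $x$ has infinite order, and $[x^myx^{-m},z]=1$ exactly when $m\in\mathcal S$. By Higman's theorem [Hi], this group embeds in a finitely presented group $H$.

We use the Adian–Rabin construction [Mi, Lemma 3.6]. Given a finite presentation and a word $w$, it adds finitely many generators and relations, depending only on the original generators and on $w$. The resulting group is trivial if $w=1$, and contains the original group otherwise.

Apply it to $H*\langle b\rangle$ and $w=[b^{-1}yb,z]$, and call the result $P$. Then $P_m=P/\langle\!\langle x^mb\rangle\!\rangle$ is the same construction applied to a presentation of $H$ in which $w=[x^myx^{-m},z]$. So $P_m$ is trivial for $m\in\mathcal S$, and $x$ has infinite order in $P_m$ otherwise.

Apply Lemma 6 to $(P,x,b)$, and then Proposition 5. This gives one fixed pair $(S,A)$. Let $C$ be the image of the line in the last assertion of Lemma 6. Choose the transverse arcs, and the coordinates at the distinguished node, algebraically over $\overline{\mathbb Q}$. We obtain tests $\mathfrak t_m$ that differ only in the arc $(t^m,t)$.

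If $m\in\mathcal S$, the test $\mathfrak t_m$ is collapsing. If $m\notin\mathcal S$, it is essential by Proposition 5(3). Proposition 1 now gives a fixed $\theta$ and a computable sequence $f_m$ with
$$\theta\in B(f_m)\iff m\notin\mathcal S.\qquad\blacksquare$$
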